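# Steiner Forest: a 1.84-approximation, and an integrality gap below 2 for the bidirected cut relaxation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic polynomial-time 1.84-approximation algorithm for Steiner Forest. The best previous ratio was 1.994. We also prove that the bidirected cut relaxation for Steiner Forest has integrality gap strictly smaller than 2, answering the question of Byrka, Grandoni and Traub.

## 1. Introduction

A Steiner Forest instance consists of a graph $G=(V,E)$, nonnegative edge costs $c$, and a set $D$ of vertex pairs. We seek a cheapest edge set connecting every pair. Its cost is denoted $\mathrm{OPT}$.

The ratio 2 of Agrawal, Klein and Ravi [1] (see also [8]) stood for over thirty years. Ahmadi, Gholami, Hajiaghayi, Jabbarzade and Mahdavi [2] improved it to $2-10^{-11}$. Gupta and Traub [9] then obtained 1.994, the best ratio known so far.

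Byrka, Grandoni and Traub [5] studied the relaxation **Forest-BCR**. Replace each edge by two opposite arcs of the same cost, and minimize $c(x)=\sum_{r\in V}\sum_e c_ex^r_e$ over $x,z\ge0$ subject to

$$\sum_{r\in V}z^r_P=1\quad(P\in D),\qquad x^r(\delta^+(U))\ge z^r_P\quad(P\in D,\ r\notin U,\ P\cap U\ne\emptyset).$$

They showed that its integrality gap lies in $[3/2,2]$ and asked whether it is below 2. They rounded half-integral solutions within a factor $16/9$, which Alimi [3] improved to $8/5$. For Steiner Tree instances the gap is below 2 [4], and in fact at most 1.898 [10]. For Steiner Forest, no polynomial-time solvable LP relaxation was known to have gap below 2 (see [10]).

**Theorem 1.** Steiner Forest has a deterministic polynomial-time 1.84-approximation algorithm.

**Theorem 2.** There is an absolute constant $\delta>0$ such that $\mathrm{OPT}\le(2-\delta)\,c(x)$ for every instance and every feasible solution $(x,z)$ of Forest-BCR.

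The two proofs are independent. Theorem 1 compares with the integral optimum, and its running time is a polynomial of very large degree. In Theorem 2 the constant $\delta$ is tiny, and we do not claim an efficient rounding.

**Ideas taken from earlier work.** Both proofs use moat growing [1, 8]. The algorithm uses Zelikovsky's relative greedy method [11], applied to the moat potential of Gupta and Traub [9]. Growing moats after their pairs are connected, and treating self-contained ("autarkic") groups of pairs separately, are ideas from [2]. The observation that a tight terminal determines the $z$-values of its pairs appears in [3] for half-integral solutions.

## 2. Moat growing

We allow parallel edges and assume positive costs, after contracting edges of cost zero. Contracting a vertex set deletes the edges and discards the pairs inside it. We identify a vertex of a contracted graph with the set of vertices it contains.

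A set $S$ *separates* a pair if it contains exactly one endpoint. Write $\mathrm{sep}(S)$ for the set of such pairs. A *terminal* is a vertex that separates a pair.

In a *growth process*, some vertices are *active*, including all terminals. The cost of each edge decreases at a rate equal to its number of active ends. An edge is contracted when its cost reaches zero. In the *standard* process, exactly the terminals are active.

Cut time into intervals at all events. A *moat* $S$ is an active vertex during one interval, and its length $y_S$ is the length of that interval. The same set in two intervals counts as two moats.

Let $\mathcal H$ be a family of vertex sets. Let $\mathrm{cost}(\mathcal H)$ be the sum of their optimal Steiner tree costs. Join two moats at time $t$ if some member of $\mathcal H$ meets both, and let $n_t(\mathcal H)$ be the number of resulting components.

**Lemma 3** (cf. [1, 8, 9])**.** Suppose a growth process turns $I$ into $I'$. A solution of $I'$, together with optimal Steiner trees for the members of $\mathcal H$, can be efficiently converted into a solution of $I$ at additional cost at most $\mathrm{cost}(\mathcal H)+2\int n_t(\mathcal H)\,dt$.

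*Proof.* Buy the Steiner trees. Go backwards in time, maintaining a solution of the current instance with the members of $\mathcal H$ contracted. To undo a contraction, add the edge of cost zero.

Before undoing a growth interval, make the solution inclusion-minimal. It is then a forest in which every leaf contains a moat. At most $n_t(\mathcal H)$ vertices contain moats, so their degrees sum to at most $2n_t(\mathcal H)$. This bounds the rate at which the cost increases. ∎

## 3. Proof of Theorem 1

The algorithm isolates a bounded range of distance scales, at the end of which few terminals remain. In this range, relative greedy gains on the large trees of the optimum, and exhaustive search gains on the small ones. Extra moat growth handles parts of the optimum that are shared with longer pairs. The algorithm branches three ways, and an averaging argument shows that one branch is good.

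Fix the constants

$$q=0.8219,\qquad \theta=0.19614,\qquad p=0.5534,\qquad \lambda=0.327,\qquad b=0.428,$$

and put $\alpha=\theta+2q=1.83994$ and $w=2(1-q)=0.3562$. They satisfy

$$\begin{gathered}\theta\ge\ln(1/q),\qquad p\alpha-\theta\ge q,\qquad q-b\alpha/2\ge b,\qquad b\alpha\le q,\qquad q-p\ge b/2,\\ (2q-p)\lambda\ge w,\qquad b(\alpha-1)\ge w,\qquad 2b(\alpha-1)\ge w+2p\lambda.\end{gathered}\tag{1}$$

Let $\varepsilon$ be a small constant with $1/\varepsilon$ a perfect square, and let $k=\varepsilon^{-1/\varepsilon}$. In this section, constants in $O(\cdot)$ do not depend on $\varepsilon$.

### 3.1 The algorithm

If the instance $I$ has no pairs, return $\emptyset$. Otherwise replace $D$, viewed as a graph, by a spanning forest of it. This does not change the feasible solutions.

**Choosing the scales.** Run the standard process. Let $n_t$ be the number of terminals just after time $t$, and let $Y(t)=\int_0^tn_s\,ds$. Let $t_1$ be the first $t>0$ with $tn_t\le\varepsilon Y(t)$. Put $t_0=t_1/k$ and $Y=Y(t_1)$.

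For $t<t_1$ we have $(\ln Y(t))'>\varepsilon/t$. Since $n_t$ is nonincreasing, it follows that

$$Y(t_0)\le\varepsilon Y,\qquad n_{t_0}/k\le\varepsilon Y/t_1,\qquad n_{t_1}\le\varepsilon Y/t_1.\tag{2}$$

Let $I_0$ be the instance at time $t_0$, with its pairs again reduced to a spanning forest $D_0$. Then $|D_0|\le n_{t_0}$. From now on, pairs are members of $D_0$.

**Stage 1.** This is the standard process from $t_0$ to $t_1$, with its clock reset to start at zero. It turns $I_0$ into $I_1$.

Two pairs become *linked* as soon as a moat of this stage separates both. The connected components of this relation are *clusters*. They only merge over time. Linked pairs have endpoints in a common vertex, so:

> **(C)** The pairs of a cluster form a connected graph, possibly with loops, on the current vertices. Hence their endpoints either all lie in one vertex, or all lie in moats that separate pairs of the cluster.

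A cluster is *small* if it has at most $k$ pairs, and *big* otherwise. A moat is *small* if the pairs it separates are in a cluster that is small at that time. A *block* is an inclusion-maximal set that is a small cluster at some time. Blocks are disjoint. Let $\tau_P\le t_1$ be the length of the initial period during which $P$ is separated and its cluster is small.

Consider the clusters that are big, or still contain a separated pair, at the end of stage 1. A vertex is *heavy* if it contains an endpoint of one of their pairs, and *light* otherwise. By (C) and (2), $I_1$ has at most $2\varepsilon Y/t_1$ heavy vertices.

**Stage 2.** Continue growing for time $t_1/\sqrt\varepsilon$. At time $s$ of this stage, a vertex is active if it is heavy or contains an endpoint of a pair $P$ with $s<\lambda\tau_P$. All terminals are heavy, so this is a growth process. Call the result $I_2$.

**Relative greedy.** Let $\Phi(\mathcal H)=2\int n_t(\mathcal H)\,dt$, integrated over stage 1. Start with $\mathcal H=\emptyset$, and consider all sets of at most $2k$ terminals of $I_0$. While some set decreases $\Phi$ by more than its Steiner tree cost, add one that minimizes the ratio of cost to decrease.

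**Profitable pairs.** For a set $D'$ of pairs that lie in blocks, define

$$\Pi(D')=\alpha\sum_{S\text{ small},\ \mathrm{sep}(S)\subseteq D'}y_S\;-\sum_{\text{blocks }Q}\mathrm{opt}(D'\cap Q),$$

where $\mathrm{opt}$ is the optimal cost of connecting the given pairs in $I_0$. This function is a sum over blocks, so exhaustive search finds a maximizer $D^*$. Put $\Pi^*=\Pi(D^*)$.

**Branching.** Compute the following solutions of $I_0$.

- **A.** Solve $I_1$ recursively and apply Lemma 3 with $\mathcal H$.
- **B.** Solve $I_2$ recursively and apply Lemma 3 with $\mathcal H$.
- **C** (only if $\Pi^*>\varepsilon Y$). Buy an optimal forest for each $D^*\cap Q$. Recursively solve $I_0$ with the pairs of $D^*$ deleted.

Lift the cheapest one to $I$ by Lemma 3 with the empty family, and return it.

**Running time.** Steiner trees and forests on a constant number of terminals can be computed in polynomial time [6], so each call takes polynomial time.

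Let $m=|D|$. The instances in A and B have at most $n_{t_1}\le\varepsilon n_0\le2\varepsilon m$ terminals. Each pair is separated by at most two moats at a time, so $\Pi^*\le2\alpha t_1|D^*|$. In branch C, (2) therefore gives $|D^*|\ge|D_0|/(4k)$. The number of calls thus satisfies

$$T(m)\le1+2T(2\varepsilon m)+T\big((1-\tfrac1{4k})m\big),$$

and is polynomial. All numbers arise by addition, halving, and multiplication by fixed rationals, so their bit lengths are polynomial.

### 3.2 The inequality to be proved

For a branch $i$, let $K_i$ be the cost it adds to the recursive solution, including the final lift. Let $\Delta_i\ge0$ be $\mathrm{OPT}(I_0)$ minus the optimum of its recursive instance. Since $\mathrm{OPT}(I_0)\le\mathrm{OPT}(I)$, Theorem 1 follows by induction if some executed branch has $K_i\le1.84\,\Delta_i$.

Fix an optimal forest $F$ of $I_0$. It crosses every moat of stage 1, so $\Delta_A\ge(1-\varepsilon)Y$. Call a quantity *negligible* if it is $O(\sqrt\varepsilon)(\Delta_A+\Delta_B)$.

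A small moat $S$ is *safe* if some tree of $F$ has exactly one edge in $\delta(S)$. Only pairs separated by $S$ use that edge, so it can be removed if $\mathrm{sep}(S)\subseteq D^*$. The moats crossed by an edge have total length at most its cost. Let $Y_u$ be the total length of the unsafe small moats. Then

$$K_C-\alpha\Delta_C\le2\varepsilon Y+\alpha Y_u-\Pi^*.$$

If branch C is not executed, then $\alpha Y_u-\Pi^*\ge-\varepsilon Y$. Since $\alpha<1.84$, it suffices for small $\varepsilon$ to prove

$$(1-p)(K_A-\alpha\Delta_A)+p(K_B-\alpha\Delta_B)+b(\alpha Y_u-\Pi^*)\le\text{negligible}.\tag{3}$$

### 3.3 Pieces and the greedy bound

Keep the edges of $F$ whose two ends lie in the same vertex of $I_2$. The resulting components of $F$, including single vertices, are *pieces*. Let $C$ be their total cost. A piece is *closed* if it is an entire tree of $F$, and *open* otherwise. Let $\tau_\pi$ be the maximum of $\tau_P$ over pairs with an endpoint in the piece $\pi$, or zero if there are none.

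A *crossing* is a pair $(e,S)$, where $S$ is a moat of either stage and $e\in F\cap\delta(S)$. It has length $y_S$ and is *owned* by the piece containing the end of $e$ in $S$.

An open piece owns a crossing of every moat $S$ that it meets. To see this, walk in $F$ from a vertex of the piece in $S$ to an edge leaving the piece, and take the first edge that leaves $S$.

A piece is *exceptional* if one of the following holds:

1. It has more than $k$ terminals of $I_0$.
2. It is closed and contains an edge of $F^+$. Here $F^+\subseteq F$ is the union of the paths of at most $n_{t_1}$ pairs that form a spanning forest of the pairs of $I_1$.
3. It is open and meets a heavy vertex at time $t_1$ of stage 2.

Other pieces are *ordinary*. By (2), there are $O(\varepsilon Y/t_1)$ pieces of the first two kinds. A piece of the third kind owns a crossing throughout the rest of stage 2. The total length of all crossings is at most $\Delta_B$, so there are $O(\sqrt\varepsilon\,\Delta_B/t_1)$ such pieces. Thus $t_1$ times the number of exceptional pieces is negligible.

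**Lemma 4.** Let $Y_1$ be the total length of the moats of stage 1. Then

$$\mathrm{cost}(\mathcal H)+\Phi(\mathcal H)\le\theta C+2qY_1+w\sum_{\pi\text{ ordinary}}\tau_\pi+\text{negligible}.$$

*Proof.* We build a reference family $\mathcal R$ with $\mathrm{cost}(\mathcal R)\le C$. Each ordinary piece contributes its set of terminals. An exceptional piece with $m$ terminals contributes at most $1+m/k$ sets of at most $2k$ terminals, spanned by edge-disjoint subtrees. To obtain them, root the piece. Repeatedly take a lowest vertex whose subtree has more than $k$ terminals, and cut off child branches holding between $k$ and $2k$ terminals in total.

Consider a component counted by $n_t(\mathcal R)$ that is met by no set from an exceptional piece. If it contains a small moat, it meets an ordinary piece with $\tau_\pi>t$. Otherwise each pair separated by one of its moats has a heavy endpoint in an ordinary piece. That piece must be closed, so it contains the other endpoint too. By (C), the component then contains all moats of a big cluster. There are at most $n_{t_0}/k$ big clusters, so

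$$\Phi(\mathcal R)\le2\sum_{\pi\text{ ordinary}}\tau_\pi+\text{negligible}.$$

The decrease in $\Phi$ caused by a given set can only shrink as $\mathcal H$ grows. Put $g=\Phi(\mathcal H)-\Phi(\mathcal R)$. If $g>C$, some member of $\mathcal R$ therefore has ratio at most $C/g$. So the greedy ratio is always at most 1, it is at most $C/g$ when $g>C$, and the procedure ends with $g\le C$. With $g_0=2Y_1-\Phi(\mathcal R)$, the final family satisfies

$$\mathrm{cost}(\mathcal H)+g\le\int_0^{g_0}\min(1,C/s)\,ds\le qg_0+C\ln(1/q).$$

Adding $\Phi(\mathcal R)$ proves the lemma. ∎

### 3.4 Income and expenses

The cost of an edge inside a piece is the total length of its crossings plus a *remainder*, which is its cost when it disappears. The piece owns this remainder. Call crossings and remainders *portions*.

The set $F^+$ is feasible for both $I_1$ and $I_2$. So every portion contributes its length to $\Delta_B$. It also contributes to $\Delta_A$ if it is a stage 1 crossing or its edge is outside $F^+$. Give portions of these two types an *income* of $\alpha-\theta=2q$ per unit length. Give all others $q\le p\alpha-\theta$. The total income is at most

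$$\alpha\big((1-p)\Delta_A+p\Delta_B\big)-\theta C.$$

By Lemmas 3 and 4, inequality (3) follows if the income plus $b\Pi^*$ covers the following expenses, up to a negligible amount:

- $2q$ per unit length of each moat of stage 1, plus $b\alpha$ if it is small and unsafe;
- $2p$ per unit length of each moat of stage 2;
- $w\tau_\pi$ for each ordinary piece $\pi$.

We first pay for the moats. What a portion has left, per unit length, is its *surplus*.

**Stage 1.** Split the expense of a moat equally among its $d\ge1$ crossings. A small moat with $d=1$ is safe. An unsafe moat crossed by two trees has $d\ge4$. Hence (1) gives:

> **(S1)** The surplus is nonnegative. It is at least $b$ if $d\ge2$, and at least $q$ if two different trees of $F$ cross the moat.

**Stage 2.** The heavy moats have total length at most $2\sqrt\varepsilon\,Y$, which is negligible.

If $F$ crosses a light moat, split its expense equally among the pieces that own a crossing of it. A piece that owns a crossing outside $F^+$ pays its share there. Otherwise it owns at least two crossings, because the paths defining $F^+$ have heavy endpoints, which lie outside the moat. It then splits its share between two of them. This gives:

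> **(S2)** Stage 2 crossings and remainders have surplus at least $q-p\ge b/2$. In a closed ordinary piece they have surplus at least $2q-2p\ge b$. If two pieces own crossings of a light moat, each has total surplus at least $2q-p$ on it.

A light moat not crossed by $F$ contains an endpoint that keeps it active, and also the whole tree of $F$ through that endpoint. This tree is a closed piece without heavy vertices. Charge the expense to it. Such a piece pays an *extra charge* of at most $2p\lambda\tau_\pi$ in total. The extra charges of exceptional pieces are negligible.

### 3.5 Each ordinary piece pays for itself

Fix an ordinary piece $\pi$ with $\tau=\tau_\pi>0$, attained by a pair $P$. Let $Q$ be the block of $P$, and let $D_\pi$ be the set of pairs of $Q$ with an endpoint in $\pi$. We must pay $w\tau$ and any extra charge.

**Case 1: some pair of $D_\pi$ has its other endpoint in a different piece $\pi'$.** Both pieces are open. Since $\pi$ is ordinary, it has no heavy vertex. By (C), all endpoints of $Q$ lie in one vertex of $I_1$. During the first $\lambda\tau$ time units of stage 2, that vertex lies in a light moat that meets both pieces. By (S2), $\pi$ has at least $(2q-p)\lambda\tau\ge w\tau$ available.

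In the other cases all pairs of $D_\pi$ lie inside $\pi$. Let $E_\pi$ be the union of their paths. We may *select* $\pi$. It then pays $b$ per unit length on every portion of $E_\pi$, and receives $b\alpha y_S$ for each small moat $S$ with $\mathrm{sep}(S)\subseteq D_\pi$.

Let $D'$ be the union of the selected sets $D_\pi$. The net amount received by all selected pieces is at most $b\Pi(D')\le b\Pi^*$. So selections are paid for. The same holds in expectation for random selections.

Call a moat of stage 1 *relevant* if it separates a pair of $D_\pi$. The number of relevant moats is nonincreasing in time. Before time $\tau$ there are at least two, and they are small. A moat of stage 1 with $d=1$ that is crossed by $E_\pi$ is relevant.

**Case 2: $\pi$ is open.** Select it with probability $1/2$. By (S1) and (S2), every portion of $E_\pi$ can pay its expected $b/2$, except stage 1 crossings with $d=1$.

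All relevant moats are small, because $\pi$ has no heavy vertex. Suppose a relevant moat $S$ has $d=1$. Every pair it separates belongs to $Q$ and has an endpoint joined to the crossing edge inside $S$. Thus $\mathrm{sep}(S)\subseteq D_\pi$, and the moat yields $b(\alpha-1)/2$ per unit length. A relevant moat with $d\ge2$ yields at least $b-b/2\ge b(\alpha-1)/2$.

The relevant moats have total length at least $2\tau$. So $\pi$ has at least $b(\alpha-1)\tau\ge w\tau$ available.

**Case 3: $\pi$ is closed.** Suppose we select it. Every portion of $E_\pi$ can pay its $b$, except stage 1 crossings with $d=1$. Each relevant moat $S$ before time $\tau$ yields at least $b(\alpha-1)$ per unit length:

- If no other tree crosses $S$, then $\mathrm{sep}(S)\subseteq D_\pi$, and the yield is at least $b\alpha-b$.
- Otherwise (S1) gives a yield of at least $q-b\ge b(\alpha-1)$.

Let $u$ be the length of time after $\tau$ during which relevant moats exist. If $u=0$, selecting $\pi$ gives $2b(\alpha-1)\tau\ge(w+2p\lambda)\tau$, as required.

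Suppose $u>0$. By the definition of $\tau$, the block $Q$ is part of a big cluster from time $\tau$ on. So $\pi$ has a heavy vertex and no extra charge. At each moment of this period, (C) leaves two possibilities.

- Some moat separates both a pair in $\pi$ and a pair in another tree. Then $\pi$ owns a crossing of surplus at least $q$.
- All separated pairs of the big cluster lie in $\pi$. We then grant $\pi$ additional income at rate $q$. All such grants total at most $qt_1n_{t_0}/k$, which is negligible.

If $u\ge\tau/2$, do not select $\pi$. It has $qu\ge w\tau$ available. Otherwise select it, and let $r\ge2$ be the number of relevant moats just before $\tau$. Then $\pi$ has at least

$$rb\big((\alpha-1)\tau-u\big)+(q-b)u\;\ge\;2b(\alpha-1)\tau-(3b-q)\tau/2\;>\;0.48\,\tau\;\ge\;w\tau .$$

This proves (3) and Theorem 1. ∎

## 4. Proof of Theorem 2

The constants and notation of Section 3 are no longer in use.

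We run a growth process on the instance together with its LP solution. Growth costs at most twice the LP cost that it removes. A Steiner vertex of degree three, or an additional component, improves the degree bound behind Lemma 3. We apply local reductions that turn this into a gain. The directed constraints imply that when terminals are about to merge, either a reduction applies or the LP has slack. The exception is a merge through a recently deactivated vertex, which we handle by averaging over scales.

### 4.1 The process

Replace each edge by parallel copies, one for each direction and each root. Every edge $e$ now has a direction, a *colour* $r\in V$, and a *mass* $x_e$. Integral solutions ignore directions and colours.

For every pair $P$, endpoint $s\in P$ and root $r$, fix a flow of value $z_P^r$ from $s$ to $r$ within the masses of colour $r$. It exists by the max-flow min-cut theorem [7]. These flows survive contraction and subdivision.

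**Legs.** The reductions will create special edges called *legs*. All other edges are *ordinary*. Legs come in *bundles*. The legs of a bundle $B$ have a common colour and a common tail, and each flow of a remaining pair sends at most a number $\varepsilon_B$ through them in total. We count legs at a discount, and account separately for the flow they carry.

For a vertex set $U$, let $a(U)$ and $R(U)$ be the masses of the ordinary edges and of the legs in $\delta(U)$. Put $X(U)=a(U)+R(U)$, and define

$$\omega(U)=\sum_B\min\{\varepsilon_B,\,x(B\cap\delta^+(U))\}+\sum_{B:\ \mathrm{colour}(B)\in U}\min\{\varepsilon_B,\,x(B\cap\delta^-(U))\},$$

$$\psi(U)=a(U)+R(U)/100+K\omega(U).$$

The constants $K\ge1$, $\gamma\le1/10$ and $N$ will be fixed later, in this order.

Suppose a terminal $v$ separates $P$. For each $r$, a flow of value $z_P^r$ leaves $v$ if $r\notin v$, and enters $v$ if $r\in v$. Hence $a(v)+\omega(v)\ge1$, and

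$$\psi(v)\ge1,\qquad R(v)\le100(\psi(v)-1),\qquad X(v)-1\le101(\psi(v)-1).\tag{4}$$

An edge of colour $r$ *points wrongly* at $v$ if it enters $v$ and $r\notin v$, or leaves $v$ and $r\in v$. Such edges have total mass at most $X(v)-1$.

**Activity and weights.** Initially only the terminals are active. A vertex created by contraction is active if it is a terminal or has $\psi\ge1.1$. Otherwise it is *deactivated*. The value $\psi(v)$ does not change while the vertex $v$ exists. The process ends when no vertex is active.

Each vertex has a weight $\beta_v$. It equals the current time $t$ for an active vertex, the time of deactivation for a deactivated vertex, and zero otherwise.

**Reductions.** At time $t$ and *scale* $i\in\{1,\dots,N\}$, put

$$\ell=\gamma^it,\qquad\sigma=\ell/2,\qquad\rho=\ell/(10^7K).$$

A nonterminal is *plain* if its weight is at most $t-\ell$, and *fresh* otherwise. A path is *short* if its cost is at most $\rho$ and its inner vertices are plain. A set $\{u,v\}$ of two terminals is *closed* if it separates no pair. There are two kinds of reduction.

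*Star.* A plain vertex has short paths to three distinct terminals. Contract a minimal tree that joins these terminals in the union of the paths. The *refund* is $\ell-3\rho$, and the *price* is zero.

*Fusion.* A set $Z$ consists of two terminals $u,v$ and some plain vertices. Inside $Z$ there is a short $u$–$v$ path, and every other vertex has short paths to both $u$ and $v$. Add a *surcharge* $\sigma$ to the cost of each edge of $\delta(Z)$ at $u$ or $v$. Add a surcharge $2\rho$ to the other edges of $\delta(Z)$. Then contract $Z$. The refund is $\ell-\rho$ if $\{u,v\}$ is closed, and $\sigma-\rho$ otherwise.

If $\{u,v\}$ is closed, some surcharges take a special form. For $s\in\{u,v\}$ and $r\notin s$, consider the ordinary edges of colour $r$ in $\delta^+(Z)$ with tail $s$. Subdivide each into a leg of cost $\sigma$ followed by the original edge. These legs form a bundle $B$, and $\varepsilon_B$ is the mass of colour $r$ entering $s$. No remaining flow of colour $r$ starts or ends in $s$, so $B$ has the required property. Legs are never subdivided.

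The price of a fusion is

$$\sum_{e\in\delta(Z)}\kappa_e\,x_e\cdot\mathrm{surcharge}(e)\;+\;2K\sigma\sum_{B\text{ new}}\varepsilon_B .$$

Here $\kappa_e=1/100$ if $e$ receives a new leg, $\kappa_e=1/100+2K$ if $e$ is already a leg, and $\kappa_e=1$ otherwise.

A reduction is *admissible* if $\text{refund}-2\cdot\text{price}\ge\ell/100$. Every star is admissible.

For a fusion, let $f$ be the mass of the ordinary edges of $\delta(Z)$ at $u,v$ that receive no leg. Let $g$ be the mass of the edges of $\delta(Z)$ at the plain vertices of $Z$. The fusion is admissible if

$$\psi(u)+\psi(v)-2\le\frac{10^{-5}}K,\qquad g\le200,\qquad f\le\begin{cases}0.9&\text{if }\{u,v\}\text{ is closed},\\0.4&\text{otherwise.}\end{cases}\tag{5}$$

Indeed, the new numbers $\varepsilon_B$ count only wrongly pointing edges. So (4) and the first two conditions give $2\cdot\text{price}\le(f+0.03)\ell$.

The process applies an admissible reduction, at any scale, whenever one exists. Otherwise it grows. Between events, admissibility is a closed condition on $t$, and nothing is admissible for small $t$. So the process is well defined. It is finite, because every reduction decreases the number of terminals and every other event decreases the number of vertices.

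### 4.2 Accounting

We use the following notation.

- $Y$ is the integral over time of the number of active vertices.
- $\xi(t)=\sum_{v\text{ active}}(\psi(v)-1)$. At most $10\,\xi(t)$ nonterminals are active at time $t$.
- The *discounted cost* of an edge is $x_ec_e$, divided by 100 if it is a leg.
- $J$ is the total discounted cost of the edges deleted by contractions, measured at deletion.

Define the gain

$$\Gamma=\int\xi(t)\,dt+J+\sum_{\text{reductions}}\ell/100 .$$

**Lemma 5.** $\mathrm{OPT}\le2Y$ and $\mathrm{OPT}+\Gamma\le2c(x)$.

*Proof.* Let $W$ be the minimum, over solutions $F$ of the current instance, of

$$c(F)+\sum_{v\text{ terminal}}t\,(\deg_Fv-2)+\sum_{v\text{ nonterminal}}\beta_v(\deg_Fv-2)^+ .$$

An inclusion-minimal solution attains the minimum. Initially $W=\mathrm{OPT}$, and finally $W=0$. Growth lowers $W$ at a rate of at most twice the number of active vertices.

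Suppose a set $Z$ is contracted. The new vertex has weight $t$. Take a minimal optimal solution after the contraction, and let $d$ be its degree at the new vertex. Add a tree $T$ inside $Z$ that contains the terminals of $Z$ and the ends of these $d$ edges, and has no other leaves. This gives a solution before the contraction.

If $T$ is empty, the objective is unchanged. Otherwise the nonterminals of $T$ have degree at least two in this solution, and $\sum_{v\in T}(\deg v-2)=d-2$. So the vertex terms in $Z$ sum to

$$t(d-2)-\sum_{v\in T\text{ nonterminal}}(t-\beta_v)(\deg v-2).$$

This is at most the term of the new vertex. It is smaller by at least $\ell$ if a plain vertex of $T$ has degree at least three, and by at least $2t$ if $d=0$.

Hence contracting an edge of cost zero does not lower $W$, and a star raises $W$ by at least its refund. For a fusion there are two cases.

- *One of the $d$ edges ends at a plain vertex of $Z$.* Join that vertex, $u$ and $v$ by a minimal tree inside two short paths. Since $u$ and $v$ are leaves of this tree, some plain vertex has degree at least three. Attach every further plain end at cost at most $\rho$. The surcharges $2\rho$ pay for $T$, so $W$ rises by at least $\ell$.
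- *All $d$ edges end at $u$ or $v$.* Let $T$ be the short $u$–$v$ path. The solution pays $d\sigma$ in surcharges. If $\{u,v\}$ is not closed, then $d\ge1$. If it is closed, then $d\ge2$ or $d=0$.

In both cases $W$ rises by at least the refund. Therefore

$$\mathrm{OPT}\le2Y-\sum\text{refunds}.\tag{6}$$

Next fix a bundle $B$ whose legs were created with cost $\sigma_B$. Let $s_e$ be the total of later surcharges on its leg $e$. We claim that each of the two terms of $B$ contributes at most $\varepsilon_B\sigma_B+\sum_{e\in B}x_es_e$ to $\int\sum_{v\text{ active}}\omega(v)\,dt$.

Count time only while the relevant vertex is active. For the first term this is the common tail, and for the second it is the vertex containing the colour. A leg shrinks while it is counted in the term, so it is counted for time at most $\sigma_B+s_e$.

- In the first term, all legs are counted from a common start. Bound the term by $\varepsilon_B$ for the first $\sigma_B$ time units, and by the mass of the counted legs afterwards.
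- In the second term, a counted leg stays counted until the tail merges with the root or the process ends. So the legs have a common finish, and the same argument applies in reversed time.

This proves the claim.

Growth removes discounted cost at rate $\sum_{v\text{ active}}(a(v)+R(v)/100)$. The total discounted cost starts at $c(x)$, stays nonnegative, and increases only through surcharges. Adding $K$ times the bounds of the claim gives

$$Y+\int\xi+J=\int\sum_{v\text{ active}}\psi(v)\,dt+J\le c(x)+\sum\text{prices}.$$

Together with (6) and admissibility, this proves the lemma. ∎

It remains to prove $Y=O(\Gamma)$.

### 4.3 The local lemma

**Lemma 6.** There is an absolute constant $C_0\ge1$, independent of $K$, $\gamma$ and $N$, with the following property. Suppose no reduction is admissible at a given time and scale. Let $M$ be a vertex set containing $j\ge2$ terminals. Then $j\le C_0\mathcal D$, where

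$$\begin{aligned}\mathcal D={}&K\sum_{v\in M\text{ terminal}}(\psi(v)-1)+\sum_{v\in M\text{ fresh}}X(v)+\sum_{e\text{ inside }M}x_e\min(1,c_e/\rho)\\&+(a(M)-1.1)^++(R(M)-110)^++\omega(M).\end{aligned}$$

*Proof.* All constants in $O(\cdot)$ are absolute.

**Step 1: splitting $M$ into parts.** For a terminal $v\in M$ and a plain vertex $q\in M$, let $d(v,q)$ be their distance through plain vertices of $M$. There is no star, so each $q$ has $d(v,q)\le\rho$ for at most two terminals. Choose $\rho'\in[\rho/2,\rho]$ uniformly at random, and define the *parts*

$$Z_{uv}=\{q:d(u,q)+d(v,q)\le\rho'\},\qquad Z_v=\{q:d(v,q)\le\rho'/2\}\setminus\bigcup_{u'\ne v'}Z_{u'v'} .$$

The parts are disjoint. A part is *attached* to the terminals in its subscript.

For the analysis only, place a midpoint on two kinds of edges. On an edge of cost at most $\rho/4$ between terminals $u,v\in M$, the midpoint joins $Z_{uv}$. On an edge between a terminal $v\in M$ and the outside of $M$, it joins $Z_v$.

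If $Z_{uv}\neq\emptyset$, then $u$, $v$ and the real vertices of $Z_{uv}$ define a fusion, because shortest paths from $Z_{uv}$ to $u$ and $v$ stay in this set.

Call an edge, and its halves, *bad* if it

- lies inside $M$ and costs more than $\rho/4$;
- is incident to a fresh vertex of $M$;
- points wrongly at a terminal of $M$; or
- joins a plain vertex in a part to a plain vertex of $M$ outside that part.

An edge $e$ is of the last kind with probability $O(c_e/\rho)$. This is because at most four terminals are within distance $\rho$ of its ends, and each distance changes by at most $c_e$ along it. By (4), we can fix $\rho'$ so that the bad edges have mass $O(\mathcal D)$.

Every good edge at a terminal of $M$ goes to a part attached to it. Every good edge on the boundary of a part goes to an attached terminal or to the outside of $M$.

**Step 2: flow inequalities.** Fix a colour $r$ and define:

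- $h^r(v,Z)$, the mass of good edges between the terminal $v$ and the part $Z$;
- $\mathrm{out}^r(Z)$ and $\mathrm{in}^r(Z)$, the masses of ordinary edges from $Z$ to the outside of $M$ and back;
- $m_v^r$, the mass of edges at $v$ that do not point wrongly at $v$;
- $\eta^r$, the mass of bad edges plus the terms of $\omega(M)$.

All four count only colour $r$. We have $\sum_r\eta^r=O(\mathcal D)$. For each pair $P$ at $v$,

$$m^r_v\ge z_P^r,\qquad\sum_r(m_v^r-z_P^r)\le X(v)-1.\tag{7}$$

Write $\lesssim$ for a family of inequalities that hold up to nonnegative errors of total $O(\mathcal D)$. For terminals attached to a part $Z$, we claim:

> **(I)** If $r\notin v\cup Z$, then $h^r(v,Z)\lesssim\mathrm{out}^r(Z)$, with the extra term $h^r(u,Z)$ on the right when $Z=Z_{uv}$ and $r\in u$.
>
> **(II)** If $r\in u\cup Z$, then $h^r(u,Z)\lesssim\mathrm{in}^r(Z)$, unless $Z=Z_{uv}$ with $\{u,v\}$ closed.

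*Proof of (I).* Fix one pair $P$ at each $v$, and decompose its flow from $v$ to $r$ into paths. By (7), these paths saturate the edges leaving $v$ up to $m_v^r-z_P^r$.

Follow each path until it leaves the first part it enters, and discard it if it has used a bad edge or a leg leaving $M$. The first such edge has its tail at $v$ or in a part attached to $v$. So each bad edge and each bundle affects at most two terminals, and at most $2\eta^r$ flow is discarded in total. A remaining path that enters a part not containing $r$ must then leave $M$ by an ordinary edge, or enter a terminal containing $r$. This proves (I).

*Proof of (II).* Take a flow of value $z^r_{P'}$ from a terminal $s\ne u$ to $r$. The terminal $s$ may lie outside $M$. Discard the paths that use a bad edge or a leg entering $M$. They carry at most $\eta^r$. The other paths enter no terminal of $M$ except one containing $r$. So they enter a part not attached to $s$ only from outside $M$, by an ordinary edge.

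If $r\in u$, this gives

$$\sum_{Z\text{ not attached to }s}\big(h^r(u,Z)-\mathrm{in}^r(Z)\big)^+\le m_u^r-z^r_{P'}+\eta^r .$$

If $r\in Z$ and $Z$ is not attached to $s$, then $\mathrm{in}^r(Z)\ge z^r_{P'}-\eta^r$. So the same right side bounds $h^r(u,Z)-\mathrm{in}^r(Z)$.

It remains to choose $s$ and $P'$. At each terminal fix two pairs leading to distinct terminals, or one pair if all its pairs lead to the same terminal. If a fixed pair of $u$ leads to a terminal not attached to $Z$, use it. Otherwise $Z=Z_{uv}$ and all pairs of $u$ lead to $v$. Let $P$ be the fixed one. Since $\{u,v\}$ is not closed, $v$ has a fixed pair $P'$ leading to some $s\notin\{u,v\}$. By (7),

$$m_u^r-z^r_{P'}\le(m_u^r-z_P^r)+(m_v^r-z^r_{P'}).$$

Each root lies in at most one terminal or part, so each colour uses $O(1)$ of these estimates. By (4) and (7), the errors total $O(\mathcal D)$. This proves (II).

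**Step 3: there are few closed sets.** Consider the closed sets $\{u,v\}\subseteq M$ with $Z_{uv}\ne\emptyset$. They are disjoint. We show that there are $O(\mathcal D)$ of them.

Only $O(\mathcal D)$ of their fusions violate the first condition of (5). Their values $g$ sum to at most $X(M)+O(\mathcal D)\le111.1+O(\mathcal D)$. So only $O(\mathcal D)$ violate the second condition. The other $n$ fusions are not admissible, so they have $f>0.9$.

For such a set, let $H$ be the mass of good edges entering $u$ or $v$ from parts other than $Z_{uv}$. Then $f\lesssim H$. All edges counted in $H$ have colours in $u\cup v$. By (II), ordinary edges of these colours enter $M$ with mass $\gtrsim H$.

They also leave $M$ with mass $\gtrsim H$. Indeed, $u$ and $v$ share a pair, so for $r\in u$, (7) and (I) give

$$\sum_Zh^r(u,Z)\lesssim\sum_Zh^r(v,Z)\lesssim\sum_Z\mathrm{out}^r(Z)+h^r(u,Z_{uv}),$$

and the case $r\in v$ is symmetric.

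Different closed sets use different colours. Hence $1.8\,n\le a(M)+O(\mathcal D)\le1.1+O(\mathcal D)$. Since $n$ is an integer, $n=O(\mathcal D)$.

**Step 4: counting.** Define

$$\mathrm{load}(Z)=\sum_{r,v}h^r(v,Z),\qquad\mathrm{ext}(Z)=\sum_r\big(\mathrm{out}^r(Z)+\mathrm{in}^r(Z)\big).$$

The total load is at least $j-O(\mathcal D)$. By Step 3 and (4), the parts of closed sets have total load $O(\mathcal D)$.

By (I) and (II), $\mathrm{load}(Z_v)\lesssim\mathrm{ext}(Z_v)$. Now let $Z=Z_{uv}$ with $\{u,v\}$ not closed. Up to the errors, the load of colour $r$ on $Z$ is at most

- $2\,\mathrm{in}^r(Z)$ if $r\in Z$;
- $\mathrm{out}^r(Z)+2\,\mathrm{in}^r(Z)$ if $r\in u\cup v$;
- $2\,\mathrm{out}^r(Z)$ otherwise.

So $\mathrm{load}(Z_{uv})\lesssim2\,\mathrm{ext}(Z_{uv})$. Summing over all parts, with each $Z_v$ counted twice, gives

$$j+\sum_v\mathrm{load}(Z_v)\le2a(M)+O(\mathcal D)\le2.2+O(\mathcal D).$$

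If $j\ge3$, this gives $j=O(\mathcal D)$.

Suppose $j=2$ and $\mathcal D$ is below a sufficiently small absolute constant. Then $Z_u$ and $Z_v$ have total load at most $0.3$, so $Z_{uv}\ne\emptyset$. By Step 3, $\{u,v\}$ is not closed. Its fusion has $f\le0.4$ and satisfies the other conditions of (5). It is therefore admissible, a contradiction. ∎

### 4.4 Averaging over time and scales

Set $K=3C_0$. Choose $\gamma\le1/10$ so that $200\cdot10^7\,C_0K\gamma\le1/4$.

Fix a scale $i$ and put $w=\gamma^{i+1}$. Let $s$ be a time at which no event occurs, so that no reduction is admissible. Its *window* is $[s,(1+2w)s]$. Define:

- $\Xi(s)$, the integral of $\xi$ over the window plus the part of $J$ incurred in it;
- $\nu(s)$, the number of reductions in the window, at any scale;
- $\mu_i(s)$, the number of deactivated vertices that are fresh at time $s$ and are contracted during the window.

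Choose $s'\in[(1+w)s,(1+2w)s]$ with $\xi(s')\le\Xi(s)/(ws)$. Each vertex at time $s'$ contains a set $M$ of vertices of time $s$. Consider the sets $M$ with at least two terminals, and let $j^*$ be their total number of terminals. The number of terminals drops by at most $j^*$ during $(s,(1+w)s]$.

We sum Lemma 6 over these sets. An admissible fusion subdivides edges of mass at most 100, by the definition of its price. The terms of $\mathcal D$ are bounded as follows.

1. *Terminals.* These terms sum to at most $K\xi(s)$.

2. *Fresh vertices.* We have $X\le100\psi$. So active ones contribute at most $1100\,\xi(s)$, and deactivated ones at most $110\,\mu_i(s)$.

3. *Edges inside the sets.* Those subdivided during the window contribute at most $100\,\nu(s)$. The others disappear by time $s'$, so their discounted cost is removed by growth inside these sets or is counted in $J$. The sets never contain more than $j^*+10\,\xi(s)$ active vertices. So these edges contribute at most
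$$\frac{100}{\rho}\Big(\Xi(s)+2ws\big(j^*+10\,\xi(s)\big)\Big),\qquad\text{where }\ \frac{ws}{\rho}=10^7K\gamma .$$

4. *Boundary terms.* An edge of $\delta(M)$ that is not subdivided is still on the boundary of the corresponding vertex at time $s'$. That vertex is active or has $\psi<1.1$. So these terms contribute $O(\xi(s')+\nu(s))$, plus $1.1/K$ for each set $M$.

After multiplication by $C_0$, the term containing $j^*$ in item 3 is at most $j^*/4$. So is the last term of item 4, because each set has at least two terminals. Therefore

$$j^*\le C_1\Big(\mu_i(s)+\xi(s)+\nu(s)+\frac{\Xi(s)}{ws}\Big),\tag{8}$$

where $C_1$ does not depend on $i$ or $N$.

Let $Y_T$ be the integral of the number of terminals. Then $Y\le Y_T+10\Gamma$. Also $Y_T$ is the sum, with multiplicity, of the times at which the number of terminals drops by one.

Integrate (8) over $s$. A drop at time $\tau$ lies in $(s,(1+w)s]$ for a set of $s$ of measure at least $w\tau/2$. A reduction at time $\tau$ contributes at most $2w\tau$ to $\int\nu$, and at least $\gamma^N\tau/100$ to $\Gamma$. Finally, $\int\Xi(s)/(ws)\,ds\le2\Gamma$. Hence

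$$\frac{Y_T}2\le\frac{C_1}{\gamma^{i+1}}\int\mu_i(s)\,ds+C_2\Gamma,\tag{9}$$

where $C_2$ depends only on $C_1$, $\gamma$ and $N$.

Now consider a vertex that is deactivated at time $\tau$ and contracted at time $(1+\zeta)\tau$. It counts in $\mu_i(s)$ only if

$$(1-\gamma^i)s<\tau\le s\le(1+\zeta)\tau\le(1+2\gamma^{i+1})s .$$

This forces $\zeta\le2\gamma^i$, and it holds on a set of $s$ of measure at most $\tau\min(\zeta,3\gamma^{i+1})$. Summing a geometric series gives

$$\sum_{i\le N:\ \zeta\le2\gamma^i}\min\big(\zeta/\gamma^{i+1},\,3\big)\le3+\frac2{1-\gamma}\le6 .$$

The number of active vertices never increases, and it drops at each deactivation. So the deactivation times sum to at most $Y$. Averaging (9) over the $N$ scales yields

$$Y_T/2\le6C_1Y/N+C_2\Gamma .$$

Take $N\ge24C_1$. Together with $Y\le Y_T+10\Gamma$, this gives $Y\le C_3\Gamma$ for an absolute constant $C_3$. By Lemma 5,

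$$2c(x)\ \ge\ \mathrm{OPT}+\frac{Y}{C_3}\ \ge\ \Big(1+\frac1{2C_3}\Big)\mathrm{OPT}.$$

This proves Theorem 2. ∎

## References

1. A. Agrawal, P. Klein, R. Ravi. When trees collide: an approximation algorithm for the generalized Steiner problem on networks. *SIAM J. Comput.* 24 (1995).
2. A. Ahmadi, I. Gholami, M. Hajiaghayi, P. Jabbarzade, M. Mahdavi. Breaking a long-standing barrier: 2−ε approximation for Steiner Forest. FOCS 2025. arXiv:2504.11398.
3. M. Alimi. An 8/5 rounding for half-integral Forest-BCR via root supports and circuit rank. arXiv:2608.21739.
4. J. Byrka, F. Grandoni, V. Traub. The bidirected cut relaxation for Steiner Tree has integrality gap smaller than 2. FOCS 2024. arXiv:2407.19905.
5. J. Byrka, F. Grandoni, V. Traub. On the bidirected cut relaxation for Steiner Forest. IPCO 2025.
6. S. Dreyfus, R. Wagner. The Steiner problem in graphs. *Networks* 1 (1971).
7. L. Ford, D. Fulkerson. Maximal flow through a network. *Canad. J. Math.* 8 (1956).
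8. M. Goemans, D. Williamson. A general approximation technique for constrained forest problems. *SIAM J. Comput.* 24 (1995).
9. A. Gupta, V. Traub. Steiner Forest: a simplified better-than-2 approximation. arXiv:2511.18460.
10. P. Paschmanns, V. Traub. The bidirected cut relaxation for Steiner Tree: better integrality gap bounds and the limits of moat growing. arXiv:2602.19879.
11. A. Zelikovsky. Better approximation bounds for the network and Euclidean Steiner tree problems. Technical report, University of Virginia, 1996.
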